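\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\Fpbar}{\overline{\mathbf{F}}_p}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Pone}{\mathbf{P}^1}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
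\newcommand{\nr}{\mathrm{nr}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ass}{Ass}

\begin{document}

\title[Localization of smooth representations]{Localization of smooth $p$-power torsion representations of $p$-adic reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ and every commutative coefficient ring, we localize the category of all smooth $p$-power torsion representations of $\GL_2(\Qp)^n$ over an explicit scheme. For Noetherian coefficients, this scheme classifies the stable localizing subcategories. We also determine which $p$-adic reductive groups admit a localization of this kind.
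\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we determine how far the localization theory of Dotto, Emerton and Gee extends. Their main result \cite[Thm.~1.1.1]{DEG} says that, if $p\ge5$, the smooth $p$-power torsion representations of $\GL_2(\Qp)$ with a fixed central character are the global sections of a stack of abelian categories on a chain of projective lines. We remove the hypotheses on the prime, the central character and the coefficients, and we allow products. We then show that the resulting base cannot be refined, and we find all the reductive groups to which the theorem generalizes.

\subsection{Statement of results for products of $\GL_2(\Qp)$}
Fix a prime $p$, an integer $n\ge0$ and a commutative ring $R$. Put $G=\GL_2(\Qp)^n$ and $K=\GL_2(\Zp)^n$, and let $\cA$ be the category of all smooth $R[G]$-modules in which every vector is killed by a power of $p$.

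In Section~\ref{ss:X} we define a surface $X_1$ over $\Fp$. Each of its $p-1$ connected components is a family of chains of projective lines, parameterized by $\Gm$. Set
\[
X=X_1^n\times_{\Fp}\Spec R/p,\qquad H=(R/p)[T_1,\dots,T_n,S_1^{\pm1},\dots,S_n^{\pm1}].
\]
For each Serre weight $\sigma$, that is, each irreducible smooth $\Fp$-representation of $K$, there is a quasi-finite morphism $f_\sigma:\Spec H\to X$, and $H$ acts by Hecke operators on $\Hom_K(\sigma,\pi)$ for all $\pi\in\cA$. If $Y\subset X$ is closed under specialization, we write $\cA_Y$ for the full subcategory of those $\pi$ such that $\Hom_K(\sigma,\pi)$ is supported on $f_\sigma^{-1}(Y)$ for every $\sigma$.

\begin{thm}\label{thm:main}
Let $p$, $n$ and $R$ be arbitrary. If $U\subset X$ is a quasi-compact open subset, then $\cA_{X\setminus U}$ is a localizing subcategory of $\cA$, and the quotients $\cA_U=\cA/\cA_{X\setminus U}$ form a stack of abelian categories for the Zariski topology of $X$.
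\end{thm}

The quasi-compact opens form a basis closed under finite intersections, so nothing is lost by restricting to them. If $R$ is Noetherian, every open is quasi-compact. In that case the theorem passes to any subcategory closed under subquotients and direct sums. This recovers the theorem of \cite{DEG}, and proves it for $p=2$ and $p=3$, as was anticipated in \cite[\S1.5]{DEG}; see Remark~\ref{rem:DEG}.

A localizing subcategory is \emph{stable} if it is closed under essential extensions. Our second result says that no finer base is available for a localization by stable subcategories.

\begin{thm}\label{thm:stable}
Suppose that $R$ is Noetherian. Then $\cA$ is locally Noetherian, and $Y\mapsto\cA_Y$ is a bijection from the specialization-closed subsets of $X$ to the stable localizing subcategories of $\cA$.
\end{thm}

\subsection{Statement of results for other groups}
Now let $\bG$ be a connected reductive group over $\Qp$; by restriction of scalars, this includes groups over any finite extension of $\Qp$. Let $K$ be a special parahoric subgroup of $G=\bG(\Qp)$, and let $\cA$ be the category of smooth representations of $G$ over an algebraically closed field $k$ of characteristic $p$. For an irreducible smooth $k$-representation $\sigma$ of $K$, put $P_\sigma=\cInd_K^G\sigma$. The centre $\cZ_\sigma$ of $\End_G(P_\sigma)$ is a finitely generated $k$-algebra \cite{HV15}. The following definition isolates the shape of the theorem of \cite{DEG}.

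\begin{defn}\label{def:Hecke}
A \emph{Hecke localization} of $\cA$ consists of a $k$-scheme $X$ of finite type, quasi-finite $k$-morphisms $f_\sigma:\Spec\cZ_\sigma\to X$, and localizing subcategories $\cA_Y$, increasing with the closed subset $Y\subset X$ and with $\cA_\emptyset=0$, such that:
\begin{enumerate}
\item[(H1)] $P_\sigma/\fa P_\sigma\in\cA_Y$ for every ideal $\fa\subset\cZ_\sigma$ with $f_\sigma(V(\fa))\subset Y$;
\item[(H2)] the categories $\cA/\cA_{X\setminus U}$ form a stack on the Zariski site of $X$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:groups}
For any prime $p$, the category $\cA$ has a Hecke localization if and only if every isotropic $\Qp$-simple factor of $\bG^{\mathrm{ad}}$ is isomorphic to $\PGL_2$.
\end{thm}

Thus the theory exists for $\SL_2$, for split $\mathrm{SO}_4$ and for quasi-split unitary groups in two variables over $\Qp$. It does not exist for $\GL_3(\Qp)$, for $\mathrm{U}(2,1)$, or for $\GL_2(F)$ with $F\ne\Qp$. The negative half proves a precise form of an expectation voiced in \cite[\S1.4]{DEG}.

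\begin{rem}
We prove Theorem~\ref{thm:stable} only for $\GL_2(\Qp)^n$. For the other groups allowed by Theorem~\ref{thm:groups} we do not claim that our base is the finest one. For the excluded groups we do not classify the stable localizing subcategories.
\end{rem}

\subsection{The relationship with earlier work}
The fibres of $X_1$ and the maps $f_\sigma$ are taken from \cite[\S\S2.5--2.6]{DEG}. See also \cite{PS} for their relation to semisimple Galois representations. The localization theorem is an input to the categorical Langlands correspondence of \cite{DEG2}; for the Steinberg block when $p=3$, see \cite{Do}.

Apart from \cite{DEG}, the closest work is that of Ardakov and Schneider \cite{AS2}. For $\SL_2(\Qp)$ with $p\ge5$ and field coefficients, they obtain a curve from the support of the pro-$p$ Iwahori $\Ext$-algebra as a bimodule, and they attach stable localizing subcategories to its open subsets. We owe to them the emphasis on stability and on supports of $\Ext$ bimodules. That stability leads to gluing is the theme of \cite{AS1}, and goes back to Gabriel's treatment of Noetherian schemes \cite{Ga}.

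The obstruction in Theorem~\ref{thm:groups} is a relative of a result of Kozio\l\ \cite{Ko}. For split groups with irreducible root system, he finds supersingular Hecke modules in the first pro-$p$ Iwahori cohomology of principal series, except in type $A_1$ over $\Qp$.

\subsection{Methods of proof}
The proof in \cite{DEG} relies on the base being a curve: proper quotients of compact inductions of Serre weights have finite length, and the functors $j_*:\cA_U\to\cA$ are exact. Both statements are false in our setting. We imitate instead the theory of associated primes. To a Serre weight and a prime of $H$ we attach a representation which embeds in each of its nonzero subobjects, and we show that finitely generated representations are built from these. It is then easy to see that $\cA_Y$ is closed under essential extensions.

The real point is that $\cA_Y$ is closed under quotients. This follows from Proposition~\ref{prop:support}, according to which the $\Ext$ groups between compact inductions are supported on $\Spec H\times_X\Spec H$. That statement is compatible with products and with change of coefficients, so it reduces to the case $n=1$, $R=\Fp$. There we check it at closed points, using Pa\v{s}k\={u}nas's list of blocks \cite{Pa14}, which is valid for all $p$.

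For the negative half of Theorem~\ref{thm:groups}, we compare the ranks of two derived Jacquet modules, using results of Heyer \cite{He1,He2}. This produces nonzero extensions between a generic principal series and a representation supported on a divisor.

\subsection{A guide to the paper}
Section~\ref{s:prelim} collects what we need about $\GL_2(\Qp)$. Theorems~\ref{thm:main} and~\ref{thm:stable} are proved in Section~\ref{s:loc}, and Theorem~\ref{thm:groups} in Section~\ref{s:groups}. The formal gluing argument is in Appendix~\ref{s:app}.

\subsection{Notation and conventions}
For a locally profinite group $\Gamma$, we denote by $\cA_R(\Gamma)$ the Grothendieck category of smooth $R[\Gamma]$-modules on which $p$ is locally nilpotent. The letter $k$ always stands for an algebraically closed field of characteristic $p$. The character $\omega$ of $\Qp^\times$ sends $x$ to $x|x|\bmod p$, and $\nr_t$ is the unramified character sending $p$ to $t$. Subobjects are taken in $\cA$, and are not assumed to be stable under any Hecke operators that may act.

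\section{Preliminaries on smooth $\GL_2(\Qp)$-representations}\label{s:prelim}

In this section $G=\GL_2(\Qp)$, $K=\GL_2(\Zp)$, and $B$ is the upper triangular Borel subgroup.

\subsection{Compact inductions and irreducible representations}
The Serre weights are the $\sigma_{r,s}=\Sym^r\Fp^2\otimes\det^s$, with $0\le r\le p-1$ and $s\in\Z/(p-1)$. For $\sigma=\sigma_{r,s}$ we put $\sigma'=\sigma_{p-1-r,r+s}$, and we call $\sigma$ \emph{exceptional} if $r\in\{0,p-1\}$.

Let $P_\sigma=\cInd_K^G\sigma$. By \cite[Prop.~8]{BL}, or \cite{HV15}, its endomorphism ring is $H_1=\Fp[T,S^{\pm1}]$, where $S$ is the action of the central element $p$. Identify an element of $\Hom_K(\sigma,\pi)=\Hom_G(P_\sigma,\pi)$ with the image $v\in\pi$ of a highest weight vector. Then
\begin{equation}\label{eq:T}
Tv=\sum_{\lambda=0}^{p-1}\smat p\lambda01v\quad(r>0),\qquad
Tv=\smat100pv+\sum_{\lambda=0}^{p-1}\smat p\lambda01v\quad(r=0).
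\end{equation}
The valuation of the determinant gives a $K$-stable grading of $P_\sigma=\Fp[G]\otimes_{\Fp[K]}\sigma$, for which $T$ and $S$ have degrees $1$ and $2$.

\begin{lem}\label{lem:P}
Let $\sigma=\sigma_{r,s}$.
\begin{enumerate}
\item $P_\sigma$ is flat over $H_1$.
\item If $r>0$, then $P_\sigma[1/T]\cong\Ind_B^G(\nr_{S/T}\omega^s\otimes\nr_T\omega^{r+s})$ over $H_1[1/T]$.
\item For exceptional $\sigma$ there are $H_1[G]$-linear injections $\epsilon:P_{\sigma'}\to P_\sigma$ of degree $1$, satisfying $\epsilon^2=T^2-S$. The cokernels $C_\sigma$ are flat over $H_1/(T^2-S)=\Fp[T^{\pm1}]$, and there are exact sequences
\begin{equation}\label{eq:C}
0\to C_{\sigma'}\to P_\sigma/(T^2-S)\to C_\sigma\to0.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
After adjoining a square root of $S$, the representation $P_\sigma$ becomes the twist of $P_\sigma/(S-1)$ by $\nr_{S^{1/2}}\circ\det$. Since $P_\sigma/(S-1)$ is free over $\Fp[T]$ by \cite[Thm.~19]{BL}, part (1) follows by flat descent. Part (2) is the comparison of compact and parabolic induction for a regular weight; see \cite[\S3]{Her} and \cite[Thm.~1.2]{HV12}.

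Part (3) is well known, but we give an argument that includes $p=2$. By twisting we may take $s=0$. The compact induction of the trivial character of the Iwahori subgroup is $P_{\sigma_{0,0}}\oplus P_{\sigma_{p-1,0}}$, and $\smat01p0$ defines an endomorphism of it with square $S$. By \eqref{eq:T} the diagonal entries of this endomorphism are $T$ and $-T$, so we may define the two maps $\epsilon$ by writing it as $\smat T{-\epsilon}\epsilon{-T}$. Squaring gives $\epsilon T=T\epsilon$ and $\epsilon^2=T^2-S$. By (1) the maps $\epsilon$ are injective, which gives \eqref{eq:C}. That sequence shows that the cokernels are torsion-free over $\Fp[T^{\pm1}]$.
\end{proof}

Let $y=(t,z)\in k\times k^\times$ be a $k$-point of $\Spec H_1$, and write $P_\sigma(y)$ for the fibre of $P_\sigma$ at $y$. We call $(\sigma,y)$ \emph{special} if $\sigma$ is exceptional and $t^2=z$. We define $\pi_\sigma(y)$ to be the fibre $C_\sigma(y)$ in the special case, and $P_\sigma(y)$ otherwise.

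\begin{thm}[Barthel--Livn\'e, Breuil]\label{thm:BLB}
Let $\sigma=\sigma_{r,s}$ and $y=(t,z)$.
\begin{enumerate}
\item $\pi_\sigma(y)$ is irreducible and admissible. If $(\sigma,y)$ is special, then $P_\sigma(y)$ is a nonsplit extension of $\pi_\sigma(y)$ by $\pi_{\sigma'}(y)$.
\item If $t=0$, then $\pi_\sigma(y)$ is supersingular. Otherwise $P_\sigma(y)$ has the same Jordan--H\"older factors as $\Ind_B^G(\nr_{z/t}\omega^s\otimes\nr_t\omega^{r+s})$.
\item The weights in the $K$-socle of $\pi_\sigma(y)$ are $\sigma$ and $\sigma'$ if $t=0$, or if $\sigma$ is exceptional and $t^2\ne z$. Otherwise $\sigma$ is the only one. For each of these weights $\tau$, the ring $H_1$ acts on $\Hom_K(\tau,\pi_\sigma(y))$ through $y$.
\end{enumerate}
\end{thm}

For $t\neq0$ see \cite[Thms.~30, 33 and 34]{BL}. For $t=0$ see \cite[Thms.~1.1, 1.3 and 3.2.4]{Br}; here a twist reduces us to $z=1$, hence to $k=\Fpbar$. In the special case, \cite{BL} shows that $P_\sigma(y)$ and $P_{\sigma'}(y)$ are nonsplit of length two and not isomorphic. So neither $\epsilon$ is surjective at $y$, and \eqref{eq:C} gives (1) in the form stated.

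\subsection{A family of chains of projective lines}\label{ss:X}
Take one copy of $\Pone\times\Gm$ over $\Fp$, with coordinates $(t,z)$, for each pair $(a,b)\in(\Z/(p-1))^2$. Let $X_1^\nu$ be the quotient of their disjoint union by the involution
\[
(a,b;t,z)\mapsto(b,a;z/t,z).
\]
It has one component $\Pone\times\Gm$ for each unordered pair $\{a,b\}$, with coordinates $(t+z/t,z)$ when $a=b$. The quotient map is finite and flat.

Let $c(a,b)\subset X_1^\nu$ be the image of the locus $t=0$ in the copy $(a,b)$. These are pairwise disjoint copies of $\Gm$. We define $X_1$ by gluing $c(a,b)$ to $c(b-1,a+1)$, compatibly with $z$, whenever these two are distinct; they then lie on different components. The scheme $X_1$ is projective over $\Gm$, and in particular separated. For $p=2$ it is $\Pone\times\Gm$.

For $\sigma=\sigma_{r,s}$ we define the quasi-finite morphism
\[
f_\sigma:\Spec H_1\to X_1,\qquad(t,z)\mapsto(s,r+s+1;t,z).
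\]
Their union factors as
\begin{equation}\label{eq:cover}
\textstyle\coprod_\sigma\Spec H_1\to X_1^\nu\to X_1,
\end{equation}
where the first map is faithfully flat, and the second is finite and surjective.

The maps $f_\sigma$ and $f_{\sigma'}$ agree on $t=0$, and they are equal if $\sigma$ is exceptional. By Theorem~\ref{thm:BLB}(3), the point $f_\sigma(y)\in X_1(k)$ therefore depends only on the isomorphism class of $\pi_\sigma(y)$. We call it the \emph{parameter} of $\pi_\sigma(y)$.

\subsection{Blocks}
A point of some $c(a,b)$ is the parameter of a single supersingular representation. Any other point $(a,b;t,z)$ of $X_1(k)$ amounts to an unordered pair of smooth characters $\chi_1=\nr_{z/t}\omega^a$ and $\chi_2=\nr_t\omega^b$. It is the parameter of exactly the Jordan--H\"older factors of
\[
\Pi_1=\Ind_B^G(\chi_1\otimes\chi_2\omega^{-1})\quad\text{and}\quad\Pi_2=\Ind_B^G(\chi_2\otimes\chi_1\omega^{-1}).
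\]

\begin{prop}\label{prop:blocks}
Let $\pi$ and $\pi'$ be representations of the form $\pi_\sigma(y)$ over $k$.
\begin{enumerate}
\item If $k=\Fpbar$ and their parameters are different, then $\Ext^1_G(\pi,\pi')=0$.
\item If their parameters are equal, there is a sequence $\pi=\pi_0,\dots,\pi_m=\pi'$ of such representations with $\pi_{i+1}\not\cong\pi_i$ and $\Ext^1_G(\pi_{i+1},\pi_i)\ne0$ for all $i$.
\end{enumerate}
\end{prop}

\begin{proof}
The sets just described are the blocks listed, for every $p$, in \cite[Cor.~1.2]{Pa14}. That result concerns finite coefficient fields. It implies (1) because $\pi$ and $\pi'$ are finitely presented, so that any extension between them descends to a finite field.

For (2), the two factors of a reducible $\Pi_i$ have nonsplit extensions in both directions, by Theorem~\ref{thm:BLB}(1). If $\chi_1\ne\chi_2$, then $\Ext^1_G(\Pi_1,\Pi_2)$ and $\Ext^1_G(\Pi_2,\Pi_1)$ are both nonzero; see \cite[Thm.~B(a)]{He2} for arbitrary $p$ and $k$. In each direction, therefore, some pair of their factors has a nonsplit extension.
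\end{proof}

\section{Localization of smooth $\GL_2(\Qp)^n$-representations}\label{s:loc}

We return to the notation $G$, $K$, $\cA$, $H$, $X$ of Theorem~\ref{thm:main}. The ring $R$ is Noetherian throughout this section, except in the proof of that theorem.

A Serre weight is now a product $\sigma=\sigma_1\boxtimes\dots\boxtimes\sigma_n$, and $f_\sigma$ is the base change of $\prod_jf_{\sigma_j}$. We put
\[
P_\sigma=\cInd_K^G(\sigma\otimes R/p),\qquad h_\sigma(\pi)=\Hom_\cA(P_\sigma,\pi)=\Hom_K(\sigma,\pi).
\]
The symbols $P_{\sigma_j}$ and $C_{\sigma_j}$ still denote the $\Fp$-representations of Section~\ref{s:prelim}. For a point $y:H\to k$ with components $y_j$, we write $\pi_\sigma(y)$ for the irreducible admissible representation $\pi_{\sigma_1}(y_1)\boxtimes\dots\boxtimes\pi_{\sigma_n}(y_n)$.

\subsection{Associated points}
Let $I$ be a set of indices $j$ for which $\sigma_j$ is exceptional. Let $(V_j,D_j)$ be $(C_{\sigma_j},H_1/(T^2-S))$ if $j\in I$, and $(P_{\sigma_j},H_1)$ if not. By Lemma~\ref{lem:P}, the representation $V_I=V_1\boxtimes\dots\boxtimes V_n$ is flat over the smooth $\Fp$-algebra $D_I=\bigotimes_jD_j$.

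\begin{defn}
An $H[G]$-module is \emph{standard of weight $\sigma$} if it has the form $V_I\otimes_{D_I}M$, where $M$ is an $H$-module killed by $T_j^2-S_j$ for all $j\in I$. For a prime $\fp$ of $H$, we let $Q_{\sigma,\fp}$ be the standard module with $M=H/\fp$ and with $I$ equal to
\[
I(\sigma,\fp)=\{j:\sigma_j\text{ is exceptional and }T_j^2-S_j\in\fp\}.
\]
\end{defn}

Equivalently, $Q_{\sigma,\fp}$ is the quotient of $P_\sigma/\fp P_\sigma$ by the images of the maps $\epsilon_j$ for $j\in I(\sigma,\fp)$, where $\epsilon_j$ is $\epsilon$ in the $j$th factor. It is flat over $H/\fp$, and its fibre at a point $y:H\to k$ with kernel $\fp$ is $\pi_\sigma(y)$. By \eqref{eq:C} and flatness, $P_\sigma/\fp P_\sigma$ has a finite filtration whose graded pieces are of the form $Q_{\tau,\fp}$, with $f_\tau=f_\sigma$.

\begin{lem}\label{lem:Q}
Let $Q=Q_{\sigma,\fp}$.
\begin{enumerate}
\item If $\phi\in h_\tau(Q)$ is nonzero, then $\phi:P_\tau\to Q$ is $H$-linear, its annihilator is $\fp$, and $f_\tau(\fp)=f_\sigma(\fp)$.
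\item Every nonzero subobject of $Q$ contains $gQ\cong Q$ for some $g\in H\setminus\fp$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $y:H\to k$ with kernel $\fp$. By flatness $Q\subset\pi_\sigma(y)$, and Theorem~\ref{thm:BLB}(3) gives $\phi\circ g=y(g)\phi=g\circ\phi$ for $g\in H$. It also gives $f_\tau(y)=f_\sigma(y)$. This proves (1).

A nonzero subobject contains a Serre weight, hence the image $W$ of some nonzero $\phi$. By (1), $W$ is an $H[G]$-submodule. As $\pi_\sigma(y)$ is irreducible, $(Q/W)\otimes_{H/\fp}k=0$, so $Q/W$ is a torsion $H/\fp$-module. Being finitely generated over $H[G]$, it is killed by a single $g\notin\fp$.
\end{proof}

\begin{prop}\label{prop:filt}
Let $\fa$ be an ideal of $H$. Every subquotient of $P_\sigma/\fa P_\sigma$ is Noetherian, and has a finite filtration with graded pieces $Q_{\tau,\fq}$, where $\fq\supset\fa$ and $f_\tau=f_\sigma$. Consequently $\cA$ is locally Noetherian, and every finitely generated object has a finite filtration with graded pieces of the form $Q_{\tau,\fq}$.
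\end{prop}

\begin{proof}
We use Noetherian induction on $\fa$, for all $\sigma$ at once. The class of objects all of whose subquotients have the stated properties is closed under subquotients and extensions. Filtering $H/\fa$, we may thus assume that $\fa=\fp$ is prime, and it is then enough to consider $Q=Q_{\sigma,\fp}$.

By Lemma~\ref{lem:Q}(2), a proper quotient of $Q$ is a quotient of $P_\sigma/(\fp,g)P_\sigma$ with $g\notin\fp$, so the inductive hypothesis applies to it. In particular all proper quotients of $Q$ are Noetherian, and therefore so is $Q$. A nonzero subobject of $Q$ is an extension of a subobject of some $Q/gQ$ by $gQ\cong Q$, so it too has a filtration as required.

For the last sentence, a finitely generated object is generated by a finite $K$-stable subgroup. It therefore has a finite filtration by quotients of the $P_\sigma$.
\end{proof}

For $\pi\in\cA$ we define the set of \emph{associated points}
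\[
\Ass(\pi)=\bigcup_\sigma f_\sigma\bigl(\Ass_Hh_\sigma(\pi)\bigr)\subset X.
\]
It is nonempty unless $\pi=0$. If $Y$ is closed under specialization, then $\pi\in\cA_Y$ if and only if $\Ass(\pi)\subset Y$. By Lemma~\ref{lem:Q}(1), $\Ass(Q_{\sigma,\fp})=\{f_\sigma(\fp)\}$.

\begin{lem}\label{lem:Ass}
If $\fp\in\Ass_Hh_\sigma(\pi)$, then $\pi$ contains $Q_{\tau,\fp}$ for some $\tau$ with $f_\tau=f_\sigma$. If $\pi_0\subset\pi$ is an essential subobject, then $\Ass(\pi_0)=\Ass(\pi)$.
\end{lem}

\begin{proof}
Let $\phi\in h_\sigma(\pi)$ have annihilator $\fp$. Choose $I'\subset I(\sigma,\fp)$ maximal such that $\phi'=\phi\circ\prod_{j\in I'}\epsilon_j$ still has annihilator $\fp$, and let $P_\tau$ be the source of $\phi'$. For $j\in I'$ we have $\phi'\circ\epsilon_j=0$, because $\epsilon_j^2\in\fp$. For the remaining $j\in I(\sigma,\fp)$, maximality shows that the maps $\phi'\circ\epsilon_j$ are killed by a common $g\notin\fp$.

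So $g\phi'$ factors through $Q_{\tau,\fp}$. Its annihilator is $\fp$, and Lemma~\ref{lem:Q}(2) therefore shows that $Q_{\tau,\fp}\to\pi$ is injective. By the same lemma, the nonzero intersection of $\pi_0$ with this subobject contains another copy of $Q_{\tau,\fp}$, which gives the second assertion.
\end{proof}

\subsection{Supports of $\Ext$ groups}
In this subsection we assume that $pR=0$, and we consider the $H$-modules $h^i_\sigma(\pi)=\Ext^i_\cA(P_\sigma,\pi)$. The forgetful functors $\cA\to\cA_{\Fp}(G)\to\cA_{\Fp}(K)$ have exact left adjoints, so
\[
h^i_\sigma(\pi)=H^i(K,\sigma^\vee\otimes_{\Fp}\pi),
\]
and the action of the $T_j$ and $S_j$ is unchanged if we forget the action of $R$. The functors $h^i_\sigma$ commute with filtered colimits, and can be computed from any resolution by representations of $G$ that are injective over $K$. They take admissible representations over a field to finite-dimensional spaces, by Lazard's finiteness results \cite{La}.

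The first step is a variant of the argument of \cite[Prop.~5.16]{Pa13}.

\begin{lem}\label{lem:closed}
Let $n=1$ and $R=\Fpbar$. If $\pi_\tau(y)$ has parameter $x$, then $h^i_\sigma(\pi_\tau(y))$ is supported on $f_\sigma^{-1}(x)$ for all $i$ and $\sigma$.
\end{lem}

\begin{proof}
Let $\cB$ be the category of unions of finite length representations whose factors all have parameter $x$. It is localizing, because $\cA$ is locally Noetherian, and its objects have no associated point other than $x$. It suffices to show that $\cB$ is stable, for then $\pi_\tau(y)$ has an injective resolution with terms in $\cB$.

Let $E$ be an injective envelope of an object of $\cB$, and let $E_0$ be its largest subobject in $\cB$. Consider the exact sequence
\[
h_\sigma(E)\to h_\sigma(E/E_0)\to h^1_\sigma(E_0).
\]
By Lemma~\ref{lem:Ass}, the first term is supported on the finite set $f_\sigma^{-1}(x)$. The last term is a union of finite-dimensional $H$-modules, by admissibility. So all associated primes of the middle term are maximal.

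If $E\ne E_0$, then Lemma~\ref{lem:Ass} gives a subobject $\pi'=\pi_\rho(y')$ of $E/E_0$, and its parameter is not $x$. Choose a finitely generated $W\subset E$ with image $\pi'$. Then $W\cap E_0$ is finitely generated, so it has finite length, and $W\to\pi'$ splits by Proposition~\ref{prop:blocks}(1). This is impossible, since $E_0$ is essential in $E$.
\end{proof}

As $X$ is separated over $R$, the fibre product of $f_\sigma$ and $f_\tau$ is a closed subscheme of $\Spec(H\otimes_RH)$. Let $J_{\sigma\tau}$ be its ideal. If $V$ is an $H[G]$-module, then $H\otimes_RH$ acts on $h^i_\sigma(V)$, the first factor through $P_\sigma$ and the second through $V$.

\begin{prop}\label{prop:support}
If $V$ is standard of weight $\tau$, then every element of $h^i_\sigma(V)$ is killed by a power of $J_{\sigma\tau}$.
\end{prop}

\begin{proof}
Call an $H[G]$-module \emph{good} if the conclusion holds for it for all $i$. Goodness passes to direct summands and filtered colimits, and if two terms of a short exact sequence are good, then so is the third.

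Suppose first that $n=1$ and $R=\Fp$, and write $\tau=\sigma_{r,s}$. Let $(V,D)$ be one of the pairs
\[
(P_\tau/T,\ H_1/T),\qquad(P_\tau[1/T],\ H_1[1/T]),\qquad(C_\tau,\ H_1/(T^2-S)),
\]
where $r>0$ in the second case and $\tau$ is exceptional in the third. In each case $V\cong V_0\otimes_{\Fp}D$ as a $D[K]$-module, with $V_0$ admissible. In the second case this follows from Lemma~\ref{lem:P}(2). In the other two, $V$ is graded and $D$ is generated by a homogeneous unit of positive degree and its inverse, so that we may take $V_0=V/(S-1)$ and $V_0=V/(T-1)$ respectively.

It follows that $h^i_\sigma(V)$ is finite free over $D$, and that its fibre at $y:D\to\Fpbar$ is $h^i_\sigma(V\otimes_{D,y}\Fpbar)$. The representation $V\otimes_{D,y}\Fpbar$ has finite length, and its factors have parameter $f_\tau(y)$. By Lemma~\ref{lem:closed}, every $\Fpbar$-point $(y',y)$ in the support of the finitely generated $H_1\otimes D$-module $h^i_\sigma(V)$ satisfies $f_\sigma(y')=f_\tau(y)$. By the Nullstellensatz, $V$ is good.

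For $r>0$, the exact sequence $0\to P_\tau\to P_\tau[1/T]\to\varinjlim_mP_\tau/T^m\to0$ now shows that $P_\tau$ is good. For $r=0$ we use $0\to P_{\tau'}\to P_\tau\to C_\tau\to0$ and $f_{\tau'}=f_\tau$.

In general, $J_{\sigma\tau}$ is generated by the $n$ ideals $J_{\sigma_j\tau_j}\subset H_1\otimes_{\Fp}H_1$. We may therefore forget the action of $R$ and assume that $R=\Fp$. Write $V=V_I\otimes_{D_I}M$. The $D_I$-module $M$ has a projective resolution of finite length, and $V_I$ is flat, so we are reduced to $V=V_I$. The tensor product of injective resolutions of the $V_j$ is a resolution of $V_I$ whose terms are injective over $K$. It gives a Hecke-equivariant K\"unneth isomorphism $h^*_\sigma(V_I)\cong\bigotimes_jh^*_{\sigma_j}(V_j)$, and we conclude by the case $n=1$.
\end{proof}

\begin{cor}\label{cor:support}
As a module over the Hecke algebra $H$ of $\sigma$, the group $h^i_\sigma(Q_{\tau,\fq})$ is supported on the preimage under $f_\sigma$ of the closure of $f_\tau(\fq)$.
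\end{cor}

\begin{proof}
If $g\in H$ vanishes on this preimage, then $g\otimes1$ lies in the radical of the ideal generated by $J_{\sigma\tau}$ and $1\otimes\fq$. So it acts locally nilpotently.
\end{proof}

\subsection{A stack of abelian categories}
We no longer assume that $pR=0$.

\begin{thm}\label{thm:AY}
Let $Y\subset X$ be closed under specialization. Then $\cA_Y$ is a stable localizing subcategory, and it contains $P_\sigma/\fa P_\sigma$ whenever $f_\sigma(V(\fa))\subset Y$. For closed $Y$, the $\cA_Y$ form a stable system of supports in the sense of Definition~\ref{def:system}.
\end{thm}

\begin{proof}
Let $\cA'_Y$ consist of the representations whose finitely generated subobjects have finite filtrations with graded pieces $Q_{\tau,\fq}$ such that $f_\tau(\fq)\in Y$. By Proposition~\ref{prop:filt} it is localizing and contains the stated quotients of $P_\sigma$. It is contained in $\cA_Y$, since $h_\sigma$ is left exact.

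Conversely, let $\pi\in\cA_Y$. Each $\pi[p^{m+1}]/\pi[p^m]$ embeds in $\pi[p]$, so to prove that $\pi\in\cA'_Y$ we may assume that $p\pi=0$, and replace $R$ by $R/p$. Let $\pi_0$ be the largest subobject of $\pi$ in $\cA'_Y$. By Corollary~\ref{cor:support}, both outer terms of
\[
h_\sigma(\pi)\to h_\sigma(\pi/\pi_0)\to h^1_\sigma(\pi_0)
\]
are supported on $f_\sigma^{-1}(Y)$. Hence $\Ass(\pi/\pi_0)\subset Y$. If $\pi/\pi_0$ were nonzero, Lemma~\ref{lem:Ass} would give it a nonzero subobject in $\cA'_Y$, contrary to the choice of $\pi_0$.

Thus $\cA_Y=\cA'_Y$ is localizing. It is stable by Lemma~\ref{lem:Ass}. Condition (S1) of Definition~\ref{def:system} is clear from the description of $\cA_Y$ by associated points. Condition (S2) holds because every nonzero object contains some $Q_{\tau,\fp}$, which has only one associated point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
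For Noetherian $R$, combine Theorem~\ref{thm:AY} with Lemmas~\ref{lem:MV} and~\ref{lem:glue}.

Let $R$ be arbitrary. Any two quasi-compact opens of $X$ are pulled back from the scheme $X_0$ attached to a finitely generated subring $R_0\subset R$. Let $U$ be the preimage of $U_0\subset X_0$, and let $Y$ and $Y_0$ be the complements. By definition, $\pi$ lies in $\cA_Y$ exactly when it lies in $\cA_{R_0}(G)_{Y_0}$. So $\cA_Y$ is localizing.

The localization functor $L_{U_0}$ of Appendix~\ref{s:app} is $R_0$-linear. For $\pi\in\cA$, therefore, $\pi\to L_{U_0}\pi$ is a morphism of $R[G]$-modules, with kernel and cokernel in $\cA_Y$. Suppose that $\pi_1\to\pi_2$ is any morphism in $\cA$ with kernel and cokernel in $\cA_Y$. Then each morphism $\pi_1\to L_{U_0}\pi$ factors uniquely through an $R_0[G]$-linear map from $\pi_2$, and uniqueness forces this map to be $R$-linear. This shows that $L_U\pi=L_{U_0}\pi$. Hence the conclusions of Lemma~\ref{lem:MV} hold over $R$, and Lemma~\ref{lem:glue} applies.
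\end{proof}

\begin{rem}\label{rem:DEG}
Let $\cB\subset\cA$ be a full subcategory closed under subquotients and direct sums. Then the $\cB\cap\cA_Y$ form a stable system of supports in $\cB$, so the corresponding quotients of $\cB$ also form a stack.

Take $n=1$, let $R$ be complete local of residue characteristic $p$, and let $\cB$ consist of the locally $\fm_R$-torsion representations with central character $\zeta$. Their associated points lie on the curve over $R/\fm_R$ given by $z=\overline\zeta(p)$ and $\omega^{a+b-1}=\overline\zeta$ on $\Zp^\times$. This is a chain of $(p-\overline\zeta(-1))/2$ lines for odd $p$, reading $\overline\zeta(-1)$ as $\pm1$, and a single line for $p=2$. For $p\ge5$ it is the curve of \cite{DEG}.

In \cite{DEG} the subcategory attached to a closed set $Y$ is defined by a condition on irreducible subquotients. The two definitions agree. Indeed, if $\pi\in\cB$ is not in $\cA_Y$, it contains some $Q_{\sigma,\fp}$ with $f_\sigma(\fp)\notin Y$. As $H/\fp$ is of finite type over a field, there is a maximal ideal $\fm\supset\fp$ with $f_\sigma(\fm)\notin Y$, and $Q_{\sigma,\fm}$ is an irreducible subquotient of $\pi$ outside $\cA_Y$.
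\end{rem}

\begin{cor}
Let $Y,Y'\subset X$ be closed under specialization.
\begin{enumerate}
\item If $Y\cap Y'=\emptyset$, then $\Ext^i_\cA(\pi,\pi')=0$ for all $\pi\in\cA_Y$, $\pi'\in\cA_{Y'}$ and $i\ge0$.
\item (Artin--Rees.) If $\pi_2\subset\pi_1\subset\pi$ and $\pi_1/\pi_2\in\cA_Y$, then there is $\pi_3\subset\pi$ with $\pi_3\cap\pi_1=\pi_2$ and $\pi/\pi_3\in\cA_Y$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), use an injective resolution of $\pi'$ with terms in $\cA_{Y'}$. For (2), extend the map from $\pi_1$ to an injective envelope of $\pi_1/\pi_2$ to all of $\pi$, and take its kernel.
\end{proof}

\subsection{The functors $j_*$}
The next result, which is not used later, shows that localization amounts to inverting Hecke operators. Let $Y\subset X$ be closed with complement $U$. Write $j^*:\cA\to\cA_U$ for the quotient functor and $j_*$ for its right adjoint.

\begin{prop}
Assume that $pR=0$. If $V$ is standard of weight $\tau$, with associated sheaf $\widetilde V$ on $\Spec H$, then $R^ij_*j^*V\cong H^i(f_\tau^{-1}(U),\widetilde V)$. If $U$ is affine, then $j_*$ is exact.
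\end{prop}

\begin{proof}
Let $\Gamma_Y\pi$ be the largest subobject of $\pi$ in $\cA_Y$. Stability gives an exact triangle $R\Gamma_Y\to\mathrm{id}\to Rj_*j^*$. By Theorem~\ref{thm:AY} we have $h_\sigma\Gamma_Y=\Gamma_{f_\sigma^{-1}(Y)}h_\sigma$. Both $\Gamma_Y$ and $h_\sigma$ preserve injectives, by stability and by flatness of $P_\sigma$ respectively. So the same identity holds for the derived functors.

Let $g\in H$ vanish on $f_\tau^{-1}(Y)$. In $H\otimes_RH[1/g]$, the ideal $J_{\sigma\tau}$ is comaximal with the ideal of $f_\sigma^{-1}(Y)$ in the first factor. By Proposition~\ref{prop:support}, the modules $h^i_\sigma(V[1/g])$ thus have no local cohomology along $f_\sigma^{-1}(Y)$. Hence $Rh_\sigma R\Gamma_Y(V[1/g])=0$ for all $\sigma$. Considering the lowest nonzero cohomology, we find that $R\Gamma_Y(V[1/g])=0$.

Now let $\check C$ be the \v{C}ech complex of $\widetilde V$ for a finite cover of $f_\tau^{-1}(U)$ by distinguished opens. We have just shown that $Rj_*j^*\check C=\check C$. The cohomology of the cone of $V\to\check C$ consists of standard modules supported on $f_\tau^{-1}(Y)$, which lie in $\cA_Y$. So $Rj_*j^*V=\check C$.

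If $U$ is affine, then so is $f_\tau^{-1}(U)$, and $R^1j_*j^*$ kills every $Q_{\tau,\fq}$. This functor commutes with filtered colimits because $\cA$ is locally Noetherian, so it vanishes by Proposition~\ref{prop:filt}.
\end{proof}

For example, if $n=1$, $R=\Fp$ and $Y$ is a closed point of the surface $X_1$, then $j_*$ is not exact.

\subsection{Classification of stable localizing subcategories}
We need to know that nonsplit extensions over a large field remain essential over $R$.

\begin{lem}\label{lem:ess}
Let $y:H\to k$ be a point, and let $0\to\pi'\to V\to\pi_\sigma(y)\to0$ be a nonsplit extension in $\cA_k(G)$, where $\pi'$ is irreducible, admissible and not isomorphic to $\pi_\sigma(y)$. Let $R$ act through $y$. Then $\pi'$ is an essential subobject of $V$ in $\cA$.
\end{lem}

\begin{proof}
If not, Lemma~\ref{lem:Ass} gives a morphism $\psi:Q=Q_{\tau,\fq}\to V$ whose composite with $V\to\pi_\sigma(y)$ is injective. Since $H$ acts on $h_\tau(\pi_\sigma(y))$ through $y$, we have $\fq=\ker y$.

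Put $H_k=H\otimes_Rk$, and let $\fm_y\subset H_k$ be the maximal ideal given by $y$. The $H_k$-module $\Hom_\cA(Q,V)\subset h_\tau(V)$ is finite-dimensional over $k$. Let $\psi_y$ be the $\fm_y$-primary component of $\psi$. It has the same nonzero composite with $V\to\pi_\sigma(y)$ as $\psi$. As the extension is nonsplit, $\psi_y$ induces a surjection $Q\otimes_HH_k/\fm_y^m\to V$ for some $m$. But every Jordan--H\"older factor of the source is isomorphic to $\pi_\tau(y)$, whereas $V$ has two nonisomorphic factors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
In view of Proposition~\ref{prop:filt} and Theorem~\ref{thm:AY}, it remains to prove bijectivity. We have $Q_{\sigma,\fp}\in\cA_Y$ if and only if $f_\sigma(\fp)\in Y$, and the $f_\sigma$ are jointly surjective. This gives injectivity.

Let $\cL$ be a stable localizing subcategory. If $y:H\to k$ has kernel $\fp$, then $\pi_\sigma(y)$ contains $Q_{\sigma,\fp}$ and is a sum of copies of it. So one lies in $\cL$ if and only if the other does.

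Suppose that $Q_{\sigma,\fp}\in\cL$ and $f_\sigma(\fp)=f_\tau(\fq)$. For a suitable $k$, we can choose $k$-points $y$ and $y'$ with kernels $\fp$ and $\fq$ and with $f_\sigma(y)=f_\tau(y')$ in $X(k)$. In particular $y$ and $y'$ agree on $R$. Applying Proposition~\ref{prop:blocks}(2) to one factor of $G$ at a time, we connect $\pi_\sigma(y)$ to $\pi_\tau(y')$ by a sequence of extensions to which Lemma~\ref{lem:ess} applies. By stability each term of the sequence lies in $\cL$. Hence $Q_{\tau,\fq}\in\cL$.

There is thus a subset $Y\subset X$ such that $Q_{\sigma,\fp}\in\cL$ exactly when $f_\sigma(\fp)\in Y$. The factorization \eqref{eq:cover} is preserved by products and base change. By going up and going down, every specialization in $X$ is therefore the image under some $f_\sigma$ of an inclusion $\fp\subset\fp'$. Since $Q_{\sigma,\fp'}$ is then a quotient of $Q_{\sigma,\fp}$, the set $Y$ is closed under specialization. Finally, $\cL$ and $\cA_Y$ contain the same objects $Q_{\sigma,\fp}$, so they are equal by Proposition~\ref{prop:filt}.
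\end{proof}

\begin{rem}
By Proposition~\ref{prop:filt}, $Y$ is closed if and only if $\cA_Y$ is the smallest stable localizing subcategory containing some Noetherian object. So the abelian category $\cA$ determines the topological space underlying $X$.
\end{rem}

\section{Other reductive groups}\label{s:groups}

We now prove Theorem~\ref{thm:groups}. The symbols $\bG$, $G$, $K$, $P_\sigma$ and $\cZ_\sigma$ have the meaning given to them before Definition~\ref{def:Hecke}.

\subsection{Existence of localizations}
Assume that $\bG^{\mathrm{ad}}$ is the product of $\PGL_2^n$ and an anisotropic group. Put
\[
G'=\SL_2(\Qp)^n\subset G^\circ=(\GL_2(\Qp)/p^\Z)^n.
\]
We will transport the results of Section~\ref{s:loc} from $G^\circ$ to $G'$, and then from $G'$ to $G$.

Both steps use the following observation. Let $\Gamma'$ be a closed cocompact normal subgroup of a $p$-adic Lie group $\Gamma$. Suppose that $C$ is a compact subgroup centralizing $\Gamma'$, with $C\cap\Gamma'=1$ and $C\Gamma'$ open. Then $\Ind_{\Gamma'}^\Gamma$ is exact, it preserves direct sums and injectives, and there is a functorial isomorphism
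\begin{equation}\label{eq:Mackey}
(\Ind_{\Gamma'}^\Gamma\pi)|_{\Gamma'}\cong\bigoplus_{g\in C\Gamma'\backslash\Gamma}\pi^g\otimes_\Z C^\infty(C,\Z).
\end{equation}
As $C^\infty(C,\Z)$ is free, the right side is a direct sum of conjugates of $\pi$.

Let $X^\circ\subset X_1$ be the projective curve $z=1$. The group scheme $\Z/(p-1)\times\mu_2$ acts on it, the first factor by $(a,b)\mapsto(a+1,b+1)$ and the second by scaling $t$. Let $X'$ be the quotient curve. For a Noetherian ring $R$, put $X'_R=(X')^n\times\Spec R/p$.

\begin{lem}\label{lem:SL2}
The category $\cA_R(G')$ has a stable system of supports on $X'_R$, each member of which is preserved by conjugation by $G^\circ$. If $\widetilde Y$ is the preimage of $Y$ in $(X^\circ)^n\times\Spec R/p$, then restriction maps $\cA_R(G^\circ)_{\widetilde Y}$ into $\cA_R(G')_Y$.
\end{lem}

\begin{proof}
By Remark~\ref{rem:DEG}, the categories $\cA_R(G^\circ)_{\widetilde Y}$ form a stable system of supports. We declare that $\pi\in\cA_R(G')_Y$ if $\Ind_{G'}^{G^\circ}\pi\in\cA_R(G^\circ)_{\widetilde Y}$. These subcategories are localizing and invariant under conjugation, and they satisfy (S1). They are stable: taking $C$ to be the central subgroup $(1+2p\Zp)^n$ in \eqref{eq:Mackey} shows that induction preserves essential extensions.

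The irreducible smooth $\Fp$-representations of $G^\circ/G'$ are the characters generated by $\omega\circ\det$ and $\nr_{-1}\circ\det$ in each factor. By \eqref{eq:T}, twisting by these moves associated points by $(a,b)\mapsto(a+1,b+1)$ and by $t\mapsto-t$. So these twists preserve $\cA_R(G^\circ)_{\widetilde Y}$. By d\'evissage, so does the functor $\pi\mapsto\pi\otimes C^\infty(G^\circ/G',\Z)=\Ind_{G'}^{G^\circ}(\pi|_{G'})$. This is the last assertion. It implies (S2), since any nonzero subobject of $\Ind_{G'}^{G^\circ}\pi$ has a nonzero $G'$-map to $\pi$.
\end{proof}

The simply connected cover of the derived group of $\bG$ gives a homomorphism $\iota:G'\to G$. Choose a discrete cocompact subgroup $\Lambda\cong\Z^d$ of the centre of $G$. Restriction defines a functor $\cA_R(G)\to\cA_{R[\Lambda]}(G')$. For closed $Y\subset X'_{R[\Lambda]}$, let $\cA_R(G)_Y$ be the preimage of $\cA_{R[\Lambda]}(G')_Y$.

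\begin{prop}\label{prop:G}
For every Noetherian ring $R$, the $\cA_R(G)_Y$ form a stable system of supports on $X'_{R[\Lambda]}$. In particular the associated quotient categories form a stack.
\end{prop}

\begin{proof}
These subcategories are localizing and satisfy (S1). The subgroup $\Gamma'=\iota(G')\Lambda$ is closed, normal and cocompact in $G$. As in Remark~\ref{rem:DEG}, $\cA_R(\Gamma')$ inherits a stable system of supports from $\cA_{R[\Lambda]}(G')$. Its members are invariant under conjugation by $G$, because $G$ acts on $G'$ through $\PGL_2(\Qp)^n$. So the largest $\Gamma'$-subobject of $\pi\in\cA_R(G)$ lying in $\cA_R(\Gamma')_Y$ is $G$-stable, which gives (S2).

Now let $\pi\in\cA_R(G)_Y$, and let $E\in\cA_R(\Gamma')_Y$ be an injective envelope of $\pi|_{\Gamma'}$. Then $\pi$ embeds in the injective object $\Ind_{\Gamma'}^GE$. This lies in $\cA_R(G)_Y$ by \eqref{eq:Mackey}, applied with $C$ a torsion-free compact open subgroup of the centralizer of $\iota(G')$. Stability follows.
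\end{proof}

\begin{proof}[Proof of the ``if'' part of Theorem~\ref{thm:groups}]
Take $X=X'_{k[\Lambda]}$. Proposition~\ref{prop:G} gives (H2), and it remains to construct the $f_\sigma$ and to check (H1).

For a Serre weight $\tau$ of $\GL_2(\Zp)^n$, write $\widetilde P_\tau$ for its compact induction to $\GL_2(\Qp)^n$ over $k$. The graded pieces $\widetilde P_\tau^{\,m}$, for $m\in\Z^n$, are the compact inductions of $\tau$ to $G'$ from the stabilizers of the various types of vertices. The space $\Hom_{G'}(\widetilde P_\tau^{\,m},\widetilde P_\tau^{\,m'})$ is the part of degree $m'-m$ of the Hecke algebra $k[T_j,S_j^{\pm1}]$. Indeed, in each factor the Hecke operators give one dimension for each distance of the appropriate parity in the tree. No distance contributes more, since $\Sym^r$ is irreducible under $\SL_2(\Fp)$, with one-dimensional unipotent invariants and coinvariants.

So this space is free of rank one over the polynomial ring in the $\theta_j=T_j^2/S_j$. In particular the $\theta_j$ commute with all $G'$-maps between direct sums of the $\widetilde P_\tau^{\,m}$, and they act canonically on any representation isomorphic to such a sum. This action is compatible with conjugation by $\GL_2(\Qp)^n$, because the $\theta_j$ are endomorphisms of $\widetilde P_\tau$.

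Let $\sigma$ be an irreducible representation of $K$. The group $\iota^{-1}(K)$ is the stabilizer of a vertex, and by Clifford's theorem its action on $\sigma$ is a multiple of a single $\tau$. By Mackey's formula, the restriction of $P_\sigma$ to $G'\times\Lambda$ is a finite direct sum of representations $k[\Lambda]\otimes\widetilde P_\tau^{\,m}$. By the previous paragraph, $H_0=k[\Lambda][\theta_1,\dots,\theta_n]$ acts on $P_\sigma$, commuting with $G$ and with $\End_G(P_\sigma)$. Moreover $\End_{G'\times\Lambda}(P_\sigma)$ is finite over $H_0$. Hence $\cZ_\sigma$ is a finite $H_0$-algebra.

Restricting $f_\tau$ to $S_1=\dots=S_n=1$ and dividing by $\mu_2^n$, we obtain a quasi-finite morphism $\Spec H_0\to X$. Let $f_\sigma$ be its composite with $\Spec\cZ_\sigma\to\Spec H_0$.

Suppose that $f_\sigma(V(\fa))\subset Y$, and let $\fa_0$ be the preimage of $\fa$ in $H_0$. By finiteness, $V(\fa_0)$ also maps into $Y$. Over $G'\times\Lambda$, the module $P_\sigma/\fa_0P_\sigma$ is a sum of direct summands of
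\[
(k[\Lambda]\otimes\widetilde P_\tau)/(\fa_0,S_1-1,\dots,S_n-1).
\]
This lies in $\cA_{k[\Lambda]}(G^\circ)_{\widetilde Y}$ by Theorem~\ref{thm:AY}. By Lemma~\ref{lem:SL2}, $P_\sigma/\fa_0P_\sigma$ lies in $\cA_Y$, and so does its quotient $P_\sigma/\fa P_\sigma$.
\end{proof}

\subsection{Derived Jacquet modules of compact inductions}
From now on $\bG$ is arbitrary. Choose a maximal split torus whose apartment contains the special point defining $K$. Let $\ell$ be its dimension, $M$ its centralizer in $G$, and $B=MN$ a minimal parabolic subgroup. Put $M_0=M\cap K$ and $N_0=N\cap K$, and let $N_1$ be the intersection of $N$ with the pro-$p$ radical of $K$.

Evaluating cocharacters of the torus at $p$ gives a central subgroup $\Lambda_M\cong\Z^\ell$ of $M$, stable under the Weyl group. Put $A=k[\Lambda_M]$ and $e=[M:\Lambda_MM_0]$. Let $\Delta$ be the set of simple relative roots, and let $\delta$ be the number of $\alpha\in\Delta$ whose root subgroup $N_\alpha$ (which includes that of $2\alpha$) has dimension one over $\Qp$.

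We use the following results of Henniart--Vign\'eras \cite[Thm.~1.2 and \S4]{HV12}; see also \cite[Ch.~III]{AHHV}, and \cite{Her} in the split case.
\begin{enumerate}
\item[(C1)] For each $\sigma$, the space of coinvariants $\lambda=\sigma_{N_0}$ is a character of $M_0$, and $(P_\sigma)_N=\cInd_{M_0}^M\lambda$. There is $T_\sigma\in\cZ_\sigma$ which is injective on $P_\sigma$ and invertible on $(P_\sigma)_N$, such that $\cZ_\sigma[1/T_\sigma]$ is the centre of $\End_M(\cInd_{M_0}^M\lambda)$.
\item[(C2)] Every smooth character $\lambda$ of $M_0$ comes from a regular weight $\sigma$, and for this weight $P_\sigma[1/T_\sigma]\cong\Ind_B^G\cInd_{M_0}^M\lambda$, compatibly with $\cZ_\sigma$. For $\lambda=1$ it is the Steinberg representation of the reductive quotient of $K$.
\end{enumerate}
By (C1), $\cZ_\sigma[1/T_\sigma]$ is a finite $A$-algebra, and $\dim V(T_\sigma)<\ell$.

By \cite[Thm.~A]{He1}, derived parabolic induction has a left adjoint. Write $H_i(N,-)$ for its cohomology in degree $-i$. These functors commute with direct sums and vanish for $i<0$, and $H_0(N,V)=V_N$. We need three facts about them.
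\begin{enumerate}
\item[(J1)] If $V_N=0$, then $\Ext^1_G(V,\Ind_B^G\rho)=\Hom_M(H_1(N,V),\rho)$, by adjunction.
\item[(J2)] $H_i(N,P_\sigma)\cong\cInd_{M_0}^MH_i(N_0,\sigma)$, where the vector space $H_i(N_0,\sigma)$ is dual to $H^i(N_0,\sigma^\vee)$ \cite[\S\S1.2 and 4]{He1}.
\item[(J3)] $H_1(N,\Ind_B^G\rho)$ has a filtration with $\delta$ graded pieces, each a subquotient of a twist of a Weyl conjugate of $\rho$. This follows from the geometrical lemma \cite[Thm.~A]{He2}, in which a Bruhat cell of dimension $i$ contributes a twist of a conjugate of $\rho$ in degree $-i$.
\end{enumerate}

\begin{lem}\label{lem:count}
Let $h=\dim_kH^1(N_1,k)$. If $h\le\delta$, then every isotropic simple factor of $\bG^{\mathrm{ad}}$ is $\PGL_2$.
\end{lem}

\begin{proof}
The group $N$ surjects onto $\prod_{\alpha\in\Delta}N_\alpha$, hence onto $\Qp^{|\Delta|}$, and the image of $N_1$ there is a lattice. So $h\ge|\Delta|\ge\delta$, and our hypothesis forces equality throughout. Thus every $N_\alpha$ is one-dimensional. It follows that the root system is reduced and that all root spaces are lines.

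The Lie algebra of an isotropic simple factor of $\bG^{\mathrm{ad}}$ is generated by its root spaces. The minimal Levi subgroup of that factor therefore acts faithfully on a sum of stable lines defined over $\Qp$, and so it is a split torus. Hence all the isotropic factors are split.

It follows that $N_1$ is the kernel of $\mathcal N(\Zp)\to\mathcal N(\Fp)$ for a Chevalley model $\mathcal N$ of $N$. This kernel surjects onto $\operatorname{Lie}\mathcal N\otimes\Fp$, so $h$ is at least the number of positive roots. As $h=|\Delta|$, every positive root is simple.
\end{proof}

\begin{prop}\label{prop:ext}
Suppose that $\bG^{\mathrm{ad}}$ has an isotropic simple factor other than $\PGL_2$. Let $\sigma$ be the Steinberg weight, and put $V=P_\sigma/T_\sigma P_\sigma$. Then for every character $\psi:\Lambda_M\to k^\times$, there is a finite-dimensional irreducible smooth representation $\rho$ of $M$, on which $\Lambda_M$ acts by $\psi$, such that $\Ext^1_G(V,\Ind_B^G\rho)\ne0$.
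\end{prop}

\begin{proof}
Put $W=H_1(N,P_\sigma)$. By (C1), we have $V_N=0$ and $H_1(N,V)=W/T_\sigma W$. The restriction of $\sigma$ to $N_0$ is the regular representation of $N_0/N_1$. By (J2) and Shapiro's lemma, $W$ is therefore free of rank $eh$ over $A$. On the other hand, (C2) gives
\[
W[1/T_\sigma]=H_1(N,P_\sigma[1/T_\sigma])=H_1(N,\Ind_B^G\cInd_{M_0}^M1),
\]
which has rank at most $e\delta$ over $A$ by (J3).

By Lemma~\ref{lem:count} we have $h>\delta$. So $T_\sigma$ is not injective on $W$, and its determinant in the domain $A$ is zero. Thus $H_1(N,V)\otimes_{A,\psi}k$ is nonzero for every $\psi$. Let $\rho$ be an irreducible quotient of it, and apply (J1).
\end{proof}

\subsection{Nonexistence of localizations}
We can now finish the proof of Theorem~\ref{thm:groups}.

\begin{proof}[Proof of the ``only if'' part of Theorem~\ref{thm:groups}]
Suppose that $\bG$ is as in Proposition~\ref{prop:ext}, and that $\cA$ has a Hecke localization. Take $\sigma$ and $V$ as in that proposition, and let $Y$ be the closure of $f_\sigma(V(T_\sigma))$. Then $\dim Y<\ell$, and $V\in\cA_Y$ by (H1).

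There are finitely many weights $\tau$, and each $f_\tau^{-1}(Y)$ has dimension less than $\ell$, by quasi-finiteness. We may therefore choose $\psi:A\to k$ such that, for all $\tau$, no point of $\Spec\cZ_\tau[1/T_\tau]$ above $\psi$ maps into $Y$. Let $\rho$ be given by Proposition~\ref{prop:ext}, and put $\Pi=\Ind_B^G\rho$.

Choose a character $\lambda\subset\rho|_{M_0}$, with corresponding regular weight $\tau$. The nonzero finite-dimensional space $\Hom_M(\cInd_{M_0}^M\lambda,\rho)$ contains an eigenvector for $\cZ_\tau[1/T_\tau]$. Its eigenvalue is a maximal ideal $\fm$ lying over $\psi$. By (C2), $\Pi$ is a quotient of
\[
P_\tau[1/T_\tau]/\fm=P_\tau/(\fm\cap\cZ_\tau)P_\tau.
\]
By (H1), $\Pi\in\cA_{\{x\}}$ for the closed point $x=f_\tau(\fm)$, and $x\notin Y$.

Consider any extension $0\to\Pi\to E\to V\to0$. Over $X\setminus Y$ the map $\Pi\to E$ is an isomorphism, and over $X\setminus\{x\}$ the object $\Pi$ is zero. So $\Pi\to E$ has a retraction over each of these two opens, and the retractions agree on the intersection, where their target is zero. The two opens cover $X$, so by (H2) the retractions glue, and the extension splits. This contradicts Proposition~\ref{prop:ext}.
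\end{proof}

\appendix
\section{Category-theoretic background}\label{s:app}

The arguments in this appendix are of a standard kind (compare \cite[Ch.~VI]{Ga} and \cite{AS1}). We include them so as to have the exact statements used above.

\subsection{Stable systems of supports}
Let $\cL$ be a localizing subcategory of a Grothendieck category $\cC$, that is, a Serre subcategory closed under direct sums. We recall from \cite[Ch.~III]{Ga} that the quotient functor $j^*:\cC\to\cC/\cL$ has a fully faithful right adjoint $j_*$. Its image consists of the objects $\pi$ such that $\Hom(-,\pi)$ and $\Ext^1(-,\pi)$ vanish on $\cL$. The functor $L=j_*j^*$ is left exact, and $\pi\to L\pi$ has kernel and cokernel in $\cL$.

Suppose that $\cL$ is stable, and let $E$ be injective. The largest subobject of $E$ in $\cL$ has no proper essential extension, so it is injective. Hence $E$ is the direct sum of an injective object of $\cL$ and an injective object which is \emph{torsion-free}, meaning that it has no nonzero subobject in $\cL$. The functor $L$ kills the first summand and fixes the second.

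\begin{defn}\label{def:system}
A \emph{stable system of supports} on a Noetherian space $X$ is a family of stable localizing subcategories $\cC_Y$, indexed by the closed subsets of $X$, such that:
\begin{enumerate}
\item[(S1)] $\cC_\emptyset=0$, $\cC_X=\cC$, and $\cC_{Y\cap Y'}=\cC_Y\cap\cC_{Y'}$;
\item[(S2)] every nonzero object of $\cC_{Y\cup Y'}$ has a nonzero subobject in $\cC_Y$ or in $\cC_{Y'}$.
\end{enumerate}
\end{defn}

We write $L_U$ for the functor $L$ attached to $\cC_{X\setminus U}$.

\begin{lem}\label{lem:MV}
Given a stable system of supports and opens $U,V\subset X$, the natural maps
\[
L_UL_V\to L_{U\cap V}\quad\text{and}\quad L_{U\cup V}\to L_U\times_{L_{U\cap V}}L_V
\]
are isomorphisms.
\end{lem}

\begin{proof}
All the functors involved are left exact, so it suffices to evaluate them on an injective object $E$. Splitting $E$ twice, we may assume that, for each of $\cC_{X\setminus U}$ and $\cC_{X\setminus V}$, it either belongs to the subcategory or is torsion-free. By (S1) and (S2), the quadruple $(L_{U\cup V}E,L_UE,L_VE,L_{U\cap V}E)$ is then one of
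\[
(0,0,0,0),\quad(E,E,0,0),\quad(E,0,E,0),\quad(E,E,E,E).
\]
In each case both assertions are clear.
\end{proof}

\subsection{Gluing}
The last lemma needs no Noetherian hypothesis.

\begin{lem}\label{lem:glue}
Let $X$ be a quasi-compact and quasi-separated scheme. Let $\cC_Y$ be an increasing family of localizing subcategories, indexed by the complements of the quasi-compact opens, with $\cC_X=\cC$. If the maps in Lemma~\ref{lem:MV} are isomorphisms for all quasi-compact opens $U$ and $V$, then $U\mapsto\cC/\cC_{X\setminus U}$ is a stack.
\end{lem}

\begin{proof}
The value on the empty set is the zero category. By quasi-compactness and induction on the size of a cover, it is enough to prove descent for the cover of $U\cup V$ by $U$ and $V$. We identify each quotient category with its image under $j_*$, so that restriction to $U$ becomes $L_U$. Applying $\Hom(\pi,-)$ to the second isomorphism of Lemma~\ref{lem:MV} shows that morphisms glue uniquely.

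Suppose that we are given objects $\pi_U$ and $\pi_V$ over $U$ and $V$, together with identifications $L_{U\cap V}\pi_U\cong\pi_{UV}\cong L_{U\cap V}\pi_V$. Put $\pi=\pi_U\times_{\pi_{UV}}\pi_V$. By the first isomorphism of Lemma~\ref{lem:MV}, the map $L_U\pi_V\to\pi_{UV}$ is an isomorphism. Since $L_U$ is left exact, the projection $L_U\pi\to\pi_U$ is an isomorphism as well. The same holds for $V$, and these two isomorphisms are compatible over $U\cap V$ by construction. So every descent datum is effective.
\end{proof}

\end{document}
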